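\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TFNP}{\mathrm{TFNP}}
\newcommand{\PPAD}{\mathrm{PPAD}}
\newcommand{\Solve}{\mathrm{Solve}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\pick}{pick}
\DeclareMathOperator{\KL}{KL}

\title{One-Way Functions Do Not Make Total Search Problems Hard\\ in a Black-Box Way}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
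\maketitle

\begin{abstract}
We prove that no black-box construction turns one-way functions into a hard total NP search problem. To this end we construct oracles $f$ and $\Solve$ with two properties.
\begin{itemize}
\item[] P1: $\Solve$ solves every instance of every black-box $\TFNP$ problem over $f$.
\item[] P2: $f$ is injective, and it is one-way against algorithms with access to $f$ and $\Solve$.
\end{itemize}
This answers the following questions negatively. They were studied by Rosen, Segev, and Shahaf in 2017, by Hub\'a\v{c}ek, Kamath, Kr\'al, and Sl\'ivov\'a in 2020, and by Folwarczn\'y, G\"o\"os, Hub\'a\v{c}ek, Maystre, and Yuan in 2024.
\begin{itemize}
\item[] Q1: Is there a black-box construction of a hard $\TFNP$ problem from one-way functions?
\item[] Q2: Is there such a construction for $\PPAD$ or another standard subclass of $\TFNP$?
\end{itemize}
Earlier separations restrict the number of solutions or the way in which the reduction calls the solver, for example to a single call. We allow any number of solutions and polynomially many adaptive calls.

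The main step is a structure theorem. For every narrow DNF tautology there is a shallow decision tree after which all but an exponentially small fraction of the assignments satisfy many terms that are disjoint on the unqueried variables.
\end{abstract}

\section{Introduction}

Megiddo and Papadimitriou \cite{MP91} introduced the class $\TFNP$ of NP search problems in which every instance has a solution. It contains factoring, local search, and the computation of Nash equilibria. No problem in $\TFNP$ is NP-hard unless $\mathrm{NP}=\mathrm{coNP}$ \cite{MP91}. Evidence for hardness is therefore usually taken from cryptography, whose most basic assumption is the existence of one-way functions. This leads to two questions.
\begin{itemize}
\item[] \textbf{Q1}: \emph{Is there a black-box construction of a hard $\TFNP$ problem from one-way functions?}
\item[] \textbf{Q2}: \emph{Is there such a construction for $\PPAD$ or another standard subclass of $\TFNP$?}
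\end{itemize}
We first summarize what is known about them.

\paragraph{Sufficient conditions.}
One-way permutations and collision-resistant hash functions give hard problems in the pigeonhole class PPP \cite{Pap94}. Hardness of $\PPAD$ follows from indistinguishability obfuscation together with one-way functions \cite{BPR15}, and from subexponential hardness of learning with errors \cite{JKKZ21}. Hub\'a\v{c}ek, Naor, and Yogev \cite{HNY17} obtain a hard total search problem from any NP problem that is hard on average, and hence from one-way functions. Their problem needs non-uniform advice or an additional derandomization assumption.

\paragraph{Known barriers.}
Simon \cite{Sim98} rules out black-box constructions of collision-resistant hash functions from one-way functions. Rudich \cite{Rud88} and Kahn, Saks, and Smyth \cite{KSS11} do the same for one-way permutations. Rosen, Segev, and Shahaf \cite{RSS17} show that a black-box construction of average-case $\PPAD$ hardness from one-way functions must produce instances with a nearly exponential number of solutions. Hub\'a\v{c}ek, Kamath, Kr\'al, and Sl\'ivov\'a \cite{HKKS20} treat arbitrary $\TFNP$ problems and exclude a class of simple reductions. Folwarczn\'y, G\"o\"os, Hub\'a\v{c}ek, Maystre, and Yuan \cite{FGHMY24} improve on this and exclude a large class of reductions that call the solver once.

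\paragraph{The random oracle model.}
A random oracle provides more than one-wayness. Relative to it, PLS is hard on average \cite{BG20}. Fleming et al.\ \cite{FGG26} recently proved the same for $\PPAD$. They also show that problems in the smaller class UEOPL can be solved on average with polynomially many oracle queries.

\paragraph{Current state of Q1 and Q2.}
A negative answer to Q1 is stated as a conjecture in \cite{FGHMY24}. For reductions with many adaptive calls and problems with many solutions, both questions have remained open; see \cite{FGG26} for a recent account.

\subsection{Our Contribution}

\paragraph{A negative answer to Q1 and Q2.}
We construct oracles $f$ and $\Solve$ with the properties P1 and P2 (Theorem~\ref{thm:oracle}). This proves the conjecture (Corollary~\ref{cor:main}). The separation holds even if the construction starts from an injective one-way function and aims only at worst-case hardness. The reduction may make polynomially many adaptive calls to the solver and to $f$, in any order. In particular, no black-box construction bases the hardness of $\PPAD$, PPA, PPP, or PLS on one-way functions. So the random oracle in \cite{BG20,FGG26} cannot be replaced by black-box use of a one-way function.

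\paragraph{A structure theorem for total search problems.}
In the query model, an instance of a total search problem is a DNF tautology of small width, and its solutions are the satisfied terms. We show that after a shallow decision tree, no small set of unqueried variables meets all solutions, except with exponentially small probability (Theorem~\ref{thm:robust}). So on a typical input, either the tree finds a solution or there are many disjoint ones.

\paragraph{Influential variables in dense CNFs.}
Suppose that several narrow CNFs have no common satisfying assignment, and that each is satisfied with probability at least $e^{-t}$. We show that one of them has a variable whose relative influence is inverse polynomial in $t$ and the other parameters (Theorem~\ref{thm:influence}). The closest earlier results are the proofs of Rudich's conjecture \cite{KSS11} and of Tardos's conjecture \cite{Smy02}, which concern two events of noticeable probability. We need many events of exponentially small probability. The recent proof of the Aaronson--Ambainis conjecture \cite{Tur26,BDST26} also builds on Reimer's lemma \cite{Rei00}, as these works and ours do. It uses certificates for a set and for its complement, whereas we have certificates on one side only, and we do not use its results.

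\subsection{Key Challenges and Conceptual Ideas}

\paragraph{Towards the oracles.}
We plant the challenge $y$ at a random position $x$ of a random function and want the solver not to notice. Avoiding solutions that mention $y$ is not enough. The solver does not know $y$, and the avoidance can itself reveal $x$. We therefore ask for more: changing the function at one position should almost never change the solver's answer.

If there are many disjoint solutions, then a distribution of maximum entropy on the solutions has this property. An adaptive reduction can steer towards rare instances, so we need many disjoint solutions for all instances at once. This is why the structure theorem must have exponentially small error.

\paragraph{Towards the structure theorem.}
Let the tautology have width $w$, and color the variables at random with $w+1$ colors. If a few variables meet all solutions, then with a small but not too small probability every solution contains a variable of color $j$. These $w+1$ events are narrow CNFs. They cannot all occur, because a solution has at most $w$ variables. So one of them has an influential variable, and querying that variable makes the event less likely.

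\section{Basic Definitions and Notations}

\paragraph{Product spaces.}
We write $[m]$ for $\{1,\dots,m\}$ and $\log$ for the logarithm to base $2$. A \emph{product space} is a set $\Omega=\prod_{x\in V}\Sigma_x$, where $V$ is a finite set of \emph{variables} and each alphabet $\Sigma_x$ is finite and nonempty. Its elements are called \emph{assignments}. Random assignments are uniform. For $f\in\Omega$, the assignment $f^{(x)}$ arises from $f$ by redrawing the value of $x$ uniformly. The \emph{influence} of $x$ on a set $K\subseteq\Omega$ is
\[\Inf_x(K)=\Pr[f\in K \text{ and } f^{(x)}\notin K].\]
For a given decision tree, $Q(f)$ denotes the set of variables that it queries on $f$.

\paragraph{Terms and DNFs.}
A \emph{term} is a partial assignment $c$, and its \emph{width} is $|\dom(c)|$. An assignment \emph{satisfies} $c$ if it extends $c$. The term \emph{meets} $Y\subseteq V$ if $\dom(c)\cap Y\neq\emptyset$, and otherwise it \emph{avoids} $Y$. A \emph{DNF} $D$ is a set of terms, and its width is the largest width of a term. An assignment satisfies $D$ if it satisfies some term of $D$. We write $K(D)$ for the set of assignments that do not satisfy $D$; this is the set defined by the CNF $\neg D$. If $K(D)=\emptyset$, then $D$ is a \emph{tautology}.

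\paragraph{Distributions.}
We write $\Delta$ for total variation distance, $H$ for entropy, and $\KL$ for relative entropy, the last two with natural logarithms. We use Pinsker's inequality $\KL(\mu\,\|\,\mu')\ge 2\Delta(\mu,\mu')^2$. For a mixture $\mu=(1-\theta)\mu_1+\theta\mu_2$ with $0<\theta<1$ we use the standard bounds
\begin{equation}\label{eq:mix}
0\le H(\mu)-(1-\theta)H(\mu_1)-\theta H(\mu_2)\le\theta\ln(e/\theta).
\end{equation}

\paragraph{Oracles and black-box constructions.}
Let $\F$ be the set of functions $f$ on nonempty bit strings with $|f(x)|=3|x|$ for all $x$. PPT stands for uniform probabilistic polynomial time. An algorithm $A$ \emph{inverts} $f$ if the probability of $f(A(1^n,f(x)))=f(x)$ for uniform $x\in\{0,1\}^n$ is a non-negligible function of $n$.

\begin{definition}\label{def:bb}
A \emph{black-box construction of a hard $\TFNP$ problem} consists of a polynomial $p$ and a deterministic polynomial-time oracle machine $M$ such that the following holds for every injective $f\in\F$.
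\begin{itemize}
\item[B1] For every instance $i$ there is an $s$ with $|s|\le p(|i|)$ such that $M^f(i,s)$ accepts.
\item[B2] For every function $S$ that maps each instance to such an $s$, there is a PPT oracle machine $A$ such that $A^{f,S}$ inverts $f$.
\end{itemize}
\end{definition}

Every fully black-box construction in the sense of \cite{RTV04} satisfies B1 and B2, whether it aims at worst-case or at average-case hardness. The definition is more liberal in that $A$ may depend on $f$ and $S$.

\section{Dense CNFs without a Common Solution Have Influential Variables}\label{sec:influence}

\begin{theorem}\label{thm:influence}
Let $m,s,w\ge1$ be integers and let $t\ge1$. Let $D_1,\dots,D_m$ be DNFs over a product space, each of width at most $w$ and with fewer than $2^s$ terms. Assume that $D_1\cup\dots\cup D_m$ is a tautology and that $\Pr[K(D_j)]\ge e^{-t}$ for all $j$. Then there are $j\in[m]$ and a variable $x$ with
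\[\Inf_x(K(D_j))>\varepsilon\cdot\Pr[K(D_j)],\]
where $\varepsilon\in(0,1)$ depends only on $m,s,w,t$, and $1/\varepsilon=O\bigl((ms)^5w^2t^3\bigr)$.
\end{theorem}

\paragraph{Idea of the proof.}
Suppose that all influences are small. We want to show that the sets $K(D_j)$ intersect about as often as independent events would. Lemma~\ref{lem:bkr} gives this up to an error term, which counts independent assignments whose satisfied terms all overlap. The error has to be small compared with $\prod_j\Pr[K(D_j)]$, and this raises two challenges.
\begin{enumerate}
\item Overlapping pairs may be rare and still outnumber the main term. We assign a price to each term and pass to sub-DNFs that are optimal for these prices. Optimality bounds the error in terms of the prices. The prices come from a linear program, which also ensures that a few optimal sub-DNFs cover all terms.
\item The prices may concentrate on a few variables. We collect these variables in a set $Q$ and give each sub-DNF its own copies of them, so that overlaps in $Q$ disappear. Since the influences are small, this hardly changes the main term. Using many copies per sub-DNF preserves the contradiction with the tautology.
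\end{enumerate}
Optimizing a density against a penalty, as in the first step, is reminiscent of the density-restoring argument of \cite{GLMWZ16}.

\subsection{An Inequality for Many DNFs}

Let $A_1,\dots,A_r$ be DNFs over $\Omega$ and let $f_1,\dots,f_r\in\Omega$. Define a graph whose vertices are the indices $l$ such that $f_l$ satisfies $A_l$. Two vertices $l\ne l'$ are adjacent if $f_l$ satisfies a term of $A_l$ and $f_{l'}$ satisfies a term of $A_{l'}$ such that these two terms have disjoint domains. Let $\kappa(f_1,\dots,f_r)$ be the number of connected components, which is $0$ if there are no vertices.

\begin{lemma}\label{lem:bkr}
For independent uniform $f,f_1,\dots,f_r\in\Omega$ we have
\[\Pr[f\text{ satisfies }A_1\cup\dots\cup A_r]\le\E\,\kappa(f_1,\dots,f_r).\]
\end{lemma}

For $r=2$ this is a form of the dual BKR inequality of Kahn, Saks, and Smyth \cite{KSS11}. The method of counting by linear independence of tensor products is due to Reimer \cite{Rei00}.

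\begin{proof}
Identify each alphabet with a cyclic group, and fix $h_1,\dots,h_r\in\Omega$. Let $U$ be the set of assignments that satisfy $A_1\cup\dots\cup A_r$. We show
\begin{equation}\label{eq:shift}
|U|\le\sum_{z\in\Omega}\kappa(z+h_1,\dots,z+h_r).
\end{equation}
The lemma then follows by averaging over independent uniform $h_1,\dots,h_r$.

Let $(e_a)_{a\in\Sigma_x}$ be the standard basis of $\R^{\Sigma_x}$, and put $e_f=\bigotimes_x e_{f(x)}$ for $f\in\Omega$. For a real parameter $\lambda$ define
\[u^l_{x,a}=(1-\lambda)e_a+\lambda e_{a-h_l(x)}\qquad\text{and}\qquad u^l_f=\bigotimes_{x\in V}u^l_{x,f(x)}.\]
Then $u^l_f=e_f$ for $\lambda=0$ and $u^l_f=e_{f-h_l}$ for $\lambda=1$. Let $I=\{(l,f)\mid f\text{ satisfies }A_l\}$. Let $\Phi_\lambda$ be the linear map on $\R^I$ that sends the unit vector $\mathbf 1_{(l,f)}$ to $u^l_f$. The rank of $\Phi_0$ is $|U|$. Since minors are polynomials in $\lambda$, the rank of $\Phi_\lambda$ is at least $|U|$ for all but finitely many $\lambda$.

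We now bound the rank from above for $\lambda$ close to $1$. For such $\lambda$, each family $(u^l_{x,a})_{a\in\Sigma_x}$ is a basis of $\R^{\Sigma_x}$. Hence, for each $l$, the vectors $u^l_f$ with $f\in\Omega$ form a basis of the tensor product.

Fix $z\in\Omega$, put $f_l=z+h_l$, and choose a spanning forest of the graph of $(f_1,\dots,f_r)$. Consider a forest edge $\{l,l'\}$, witnessed by terms $c\in A_l$ and $c'\in A_{l'}$ with disjoint domains. Define
\[g=\bigotimes_{x\in\dom(c)}u^l_{x,f_l(x)}\ \otimes\bigotimes_{x\notin\dom(c)}u^{l'}_{x,f_{l'}(x)}.\]
The expansion of $g$ in the basis $(u^l_f)_f$ involves only assignments that extend $c$. Its expansion in the basis $(u^{l'}_f)_f$ involves only assignments that agree with $f_{l'}$ outside $\dom(c)$, and these extend $c'$. So the difference of the two coefficient vectors is an element of $\R^I$ in the kernel of $\Phi_\lambda$. It depends continuously on $\lambda$ near $1$. For $\lambda=1$ we have $g=e_z$, and the kernel element is $\mathbf 1_{(l,f_l)}-\mathbf 1_{(l',f_{l'})}$.

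Each element $(l,f)\in I$ corresponds to a vertex in the graph of exactly one $z$, namely $z=f-h_l$. So for $\lambda=1$, the kernel elements obtained from all $z$ and all forest edges are the signed incidence vectors of a forest on $I$. They are linearly independent, and they remain so for $\lambda$ close to $1$. Their number is $|I|-\sum_z\kappa(z+h_1,\dots,z+h_r)$. Hence the rank of $\Phi_\lambda$ is at most the right-hand side of \eqref{eq:shift}.
\end{proof}

\subsection{Preparation of the Proof}

We fix the parameters
\[r=ms,\quad \tau=t+1,\quad \Lambda=4\tau,\quad \delta=\frac1{16r^3w\Lambda},\quad k=\lceil r\tau\rceil+1,\quad q=\Bigl\lceil\frac{4wm\tau}{\delta}\Bigr\rceil,\quad \varepsilon=\frac1{2kq}.\]
Then $1/\varepsilon=O(r^5w^2t^3)$. For the rest of Section~\ref{sec:influence} we assume that Theorem~\ref{thm:influence} fails, that is,
\begin{equation}\label{eq:small}
\Inf_x(K(D_j))\le\varepsilon\Pr[K(D_j)]\qquad\text{for all $j$ and $x$.}
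\end{equation}

\paragraph{States.}
Let $Q\subseteq V$. A \emph{$Q$-state} is a tuple $\omega=(f^1,\dots,f^k)$ of assignments that agree outside $Q$. In a random $Q$-state, the common part and the $k$ restrictions to $Q$ are independent and uniform. For a DNF $A$, let $\Sat_A(\omega)$ be the set of terms of $A$ that are satisfied by at least one $f^i$. Put
\[z_Q(A)=\Pr[\Sat_A(\omega)=\emptyset].\]
For an assignment $g$ to $V\setminus Q$, let $\pi_A(g)$ be the fraction of its extensions that lie in $K(A)$. Then $z_Q(A)=\E_g[\pi_A(g)^k]$.

\begin{claim}\label{cl:z}
\begin{enumerate}
\item[(i)] $z_{Q\cup\{x\}}(A)\le z_Q(A)$ for all $A$, $Q$, and $x$.
\item[(ii)] If $|Q|\le q$ and $A\subseteq D_j$, then $z_Q(A)\ge e^{-\tau}$.
\end{enumerate}
\end{claim}
\begin{proof}
To (i): Adding a new variable $x$ to $Q$ moves the average over $x$ inside the $k$-th power. So the statement is Jensen's inequality.

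To (ii): Let $K=K(D_j)$. Transform $f^1$ into $f^2$ by changing the variables of $Q$ one at a time. Two consecutive hybrids are distributed like $(f,f^{(x)})$ for the variable $x$ that is changed. By \eqref{eq:small} we get $\Pr[f^1\in K,\ f^2\notin K]\le q\varepsilon\Pr[K]$, and the same holds for $f^3,\dots,f^k$. Hence
\[z_Q(A)\ge z_Q(D_j)\ge(1-kq\varepsilon)\Pr[K]\ge e^{-t}/2\ge e^{-\tau}.\qedhere\]
\end{proof}

\paragraph{Prices.}
Let $|Q|\le q$ and $j\in[m]$. Each term $c\in D_j$ gets the \emph{budget}
\[\beta_Q(c)=\frac{w+|\dom(c)\setminus Q|}{4w}\in\Bigl[\frac14,\frac12\Bigr].\]
Consider the following linear program over probability distributions on sub-DNFs $A\subseteq D_j$:
\[\text{maximize }\ \E[\ln z_Q(A)]\quad\text{subject to}\quad\Pr[c\notin A]\le\beta_Q(c)\ \text{ for all }c\in D_j.\]
(Meaning: We may drop terms in order to make the DNF fail more often, but no term may be dropped too often.)

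The choice $A=D_j$ is feasible. By Claim~\ref{cl:z}(ii), the optimal value $\val_j(Q)$ lies in $[-\tau,0]$.

A \emph{price vector} is a function $\nu\colon D_j\to\R_{\ge0}$. For $B\subseteq D_j$ we write $\nu(B)=\sum_{c\in B}\nu(c)$. For a variable $x$ we write $\nu[x]$ for the total price of the terms that meet $\{x\}$. By linear programming duality, $\val_j(Q)$ is the minimum over all price vectors of
\begin{equation}\label{eq:dual}
\Gamma_{j,Q}(\nu)=\sum_{c\in D_j}\nu(c)\beta_Q(c)+\max_{A\subseteq D_j}\bigl(\ln z_Q(A)-\nu(D_j\setminus A)\bigr).
\end{equation}
We call $\nu$ \emph{optimal} for $(j,Q)$ if it attains this minimum. By complementary slackness, if $\nu$ is optimal, then every $A$ in the support of an optimal distribution attains the maximum in \eqref{eq:dual}.

\begin{claim}\label{cl:Q}
There are a set $Q$ with $|Q|\le q$ and, for each $j\in[m]$, an optimal price vector $\nu$ for $(j,Q)$ such that $\nu(D_j)\le\Lambda$ and $\nu[x]\le\delta$ for all $x\notin Q$.
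\end{claim}
\begin{proof}
The first bound holds for every optimal $\nu$. Taking $A=D_j$ in \eqref{eq:dual} gives
\[0\ge\val_j(Q)\ge\nu(D_j)/4-\tau.\]

For the second bound, let $|Q|<q$ and $x\notin Q$. Adding $x$ to $Q$ lowers the budget of each term that meets $\{x\}$ by $1/(4w)$. Together with Claim~\ref{cl:z}(i), every optimal $\nu$ for $(j,Q)$ satisfies
\begin{equation}\label{eq:drop}
\val_j(Q\cup\{x\})\le\Gamma_{j,Q\cup\{x\}}(\nu)\le\val_j(Q)-\frac{\nu[x]}{4w}.
\end{equation}
Start with $Q=\emptyset$. As long as there are $j$, an optimal $\nu$ for $(j,Q)$, and $x\notin Q$ with $\nu[x]>\delta$, add $x$ to $Q$. By \eqref{eq:drop}, no value $\val_i(Q)$ increases in such a step, and their sum decreases by more than $\delta/(4w)$. After $q$ steps the sum would be smaller than $-m\tau$, which is impossible. So the process stops earlier.
\end{proof}

\paragraph{A cover by optimal sub-DNFs.}
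We fix $Q$ and the price vectors from Claim~\ref{cl:Q}. For each $j$, draw $s$ sub-DNFs of $D_j$ independently from an optimal distribution. A given term is missing from all of them with probability at most $2^{-s}$. Since $|D_j|<2^s$, some outcome covers all of $D_j$.

We obtain $r=ms$ DNFs $A_1,\dots,A_r$ whose union is a tautology. Let $\nu_l$ be the price vector of the $D_j$ from which $A_l$ was drawn. We abbreviate
\[\Sat_l=\Sat_{A_l},\qquad z_l=z_Q(A_l),\qquad Z=z_1\cdots z_r.\]
By Claim~\ref{cl:z}(ii) we have $Z\ge e^{-r\tau}$.

\begin{claim}\label{cl:price}
Let $\omega$ be a random $Q$-state and let $l\in[r]$.
\begin{enumerate}
\item[(i)] If $B\subseteq A_l$, then $\Pr[\Sat_l(\omega)\subseteq B]\le e^{\nu_l(B)}z_l$.
\item[(ii)] If $Y\subseteq V\setminus Q$, then $\Pr[\text{all terms in }\Sat_l(\omega)\text{ meet }Y]\le e^{\delta|Y|}z_l$.
\end{enumerate}
Both events include the event $\Sat_l(\omega)=\emptyset$, which has probability $z_l$.
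\end{claim}
\begin{proof}
The probability in (i) is $z_Q(A_l\setminus B)$. Since $A_l$ attains the maximum in \eqref{eq:dual}, we have $\ln z_Q(A_l\setminus B)-\nu_l(B)\le\ln z_l$. For (ii), apply (i) to the terms of $A_l$ that meet $Y$. Their total price is at most $\delta|Y|$.
\end{proof}

\subsection{Deriving the Contradiction}

Let $\omega_1,\dots,\omega_r$ be independent random $Q$-states. Call $l$ \emph{active} if $\Sat_l(\omega_l)\neq\emptyset$. Two indices $l\ne l'$ are \emph{in conflict} if both are active and every $c\in\Sat_l(\omega_l)$ shares a variable outside $Q$ with every $c'\in\Sat_{l'}(\omega_{l'})$. Let $G$ be the graph on the active indices in which two indices are adjacent if they are not in conflict. Let $\kappa$ be its number of components.

\begin{claim}\label{cl:pair}
Two given indices $l\ne l'$ are in conflict with probability at most $4w\delta\Lambda\, z_lz_{l'}$.
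\end{claim}
\begin{proof}
We use $w\delta\le1$ and the inequality $e^a-1\le2a$ for $0\le a\le1$. Fix $\omega_{l'}$ such that $l'$ is active. Let $B(\omega_{l'})$ be the set of all $c\in A_l$ such that every term in $\Sat_{l'}(\omega_{l'})$ meets $\dom(c)\setminus Q$.

For any one $c'\in\Sat_{l'}(\omega_{l'})$, all terms in $B(\omega_{l'})$ meet $\dom(c')\setminus Q$. Hence $\nu_l(B(\omega_{l'}))\le w\delta$. A conflict means that $\emptyset\ne\Sat_l(\omega_l)\subseteq B(\omega_{l'})$. By Claim~\ref{cl:price}(i), its probability over $\omega_l$ is at most $2\nu_l(B(\omega_{l'}))\,z_l$.

Averaging over $\omega_{l'}$, the probability of a conflict is at most
\[2z_l\sum_{c\in A_l}\nu_l(c)\cdot\Pr[\,l'\text{ is active and }c\in B(\omega_{l'})\,].\]
By Claim~\ref{cl:price}(ii) for $l'$ and $Y=\dom(c)\setminus Q$, each probability in this sum is at most $(e^{w\delta}-1)z_{l'}\le2w\delta z_{l'}$. The prices sum to at most $\Lambda$.
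\end{proof}

\begin{claim}\label{cl:kappa}
$\E\,\kappa\le1-3Z/4$.
\end{claim}
\begin{proof}
If $\kappa\ge2$, then there are indices $l<l'$ in different components, and these are in conflict. Every other index $i$ is inactive, or it is in conflict with $l$ or with $l'$.

Fix $l,l'$ and states $\omega_l,\omega_{l'}$ for which they are in conflict. Choose $c\in\Sat_l(\omega_l)$ and $c'\in\Sat_{l'}(\omega_{l'})$, and let $Y=(\dom(c)\cup\dom(c'))\setminus Q$. The condition on $i$ implies that all terms in $\Sat_i(\omega_i)$ meet $Y$. By Claim~\ref{cl:price}(ii), this has probability at most $e^{2w\delta}z_i$, independently for the different $i$. With Claim~\ref{cl:pair} and $e^{2w\delta r}\le2$ we get
\[\Pr[\kappa\ge2]\le\binom r2\cdot4w\delta\Lambda\cdot e^{2w\delta r}\cdot Z\le4r^2w\delta\Lambda\,Z=\frac Z{4r}.\]
Moreover $\Pr[\kappa=0]=Z$ and $\kappa\le r$. Hence $\E\,\kappa\le(1-Z)+r\Pr[\kappa\ge2]\le1-3Z/4$.
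\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:influence}]
Define a product space $\Omega^*$ as follows. It has the variables of $V\setminus Q$, and it has a copy $(x,l,i)$ of each $x\in Q$ for all $l\in[r]$ and $i\in[k]$. A copy has the same alphabet as $x$. For $c\in A_l$ and $i\in[k]$, form a term over $\Omega^*$ by renaming each $x\in\dom(c)\cap Q$ to $(x,l,i)$. Let $A_l^*$ be the set of these terms.

For each $l$, a uniform assignment in $\Omega^*$ determines a random $Q$-state $\omega$ through its values on $V\setminus Q$ and on the copies with index $l$. The assignment satisfies a renamed version of $c\in A_l$ if and only if $c\in\Sat_l(\omega)$. For $l\ne l'$, terms of $A_l^*$ and $A_{l'}^*$ have disjoint domains if and only if the original terms share no variable outside $Q$. So the graph of Lemma~\ref{lem:bkr} for $A_1^*,\dots,A_r^*$ is distributed like $G$. By that lemma and Claim~\ref{cl:kappa},
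\[\Pr[K(A_1^*\cup\dots\cup A_r^*)]\ge 3Z/4>e^{-r\tau-1}\ge e^{-k}.\]

On the other hand, $A_1\cup\dots\cup A_r$ is a tautology. So $\sum_l(1-\pi_{A_l}(g))\ge1$ for every assignment $g$ to $V\setminus Q$. This gives
\[\Pr[K(A_1^*\cup\dots\cup A_r^*)]=\E_g\prod_{l=1}^r\pi_{A_l}(g)^k\le\E_g\exp\Bigl(-k\sum_{l=1}^r(1-\pi_{A_l}(g))\Bigr)\le e^{-k}.\]
The two bounds contradict each other, so assumption \eqref{eq:small} is false.
\end{proof}

\section{Narrow Tautologies Have Stable Solvers}\label{sec:stable}

\paragraph{Idea of the construction.}
We erase each unqueried variable with probability $1/(w+1)$ and track the probability that all solutions are destroyed. Robustness under random erasure is familiar from Rossman's robust sunflowers \cite{Ros14}. As long as this probability is not tiny, Theorem~\ref{thm:influence} provides a query that reduces it. Afterwards we choose a solution as randomly as possible, subject to using each unqueried variable only rarely. Obtaining stability from entropy maximization under such caps is a known idea in differential privacy; see for example \cite{BCS20}.

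\subsection{Many Disjoint Solutions}

\begin{definition}
Fix a DNF $D$ and a decision tree. An assignment $f$ is \emph{$k$-robust} if for every $Y\subseteq V\setminus Q(f)$ with $|Y|\le k$, it satisfies a term of $D$ that avoids $Y$.
\end{definition}

\begin{theorem}\label{thm:robust}
Let $w,L,k,u\ge1$ be integers. Let $D$ be a tautology of width at most $w$ over a product space with $1+\sum_x|\Sigma_x|\le2^L$. Then there is a decision tree of depth polynomial in $w,L,k,u$ such that a random assignment is $k$-robust with probability at least $1-e^{-u}$.
\end{theorem}
\begin{proof}
Put $m=w+1$, $p=1/m$, $s=w(L+w)+1$, and $t=u+1+k\ln m$. Let $\varepsilon$ be the number that Theorem~\ref{thm:influence} provides for $m,s,w,t$.

For a partial assignment $\rho$, let $D|_\rho$ arise from $D$ by deleting the terms that contradict $\rho$ and removing the variables of $\rho$ from the other terms. This is a tautology over the variables $V\setminus\dom(\rho)$. Let $f$ be a random assignment to these variables, and let $T$ contain each of them independently with probability $p$. Define
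\[\Psi(\rho)=\Pr[\text{every term of $D|_\rho$ that is satisfied by $f$ meets $T$}].\]

\begin{claim}\label{cl:step}
If $\Psi(\rho)\ge e^{-t}$, then there is a variable $x\notin\dom(\rho)$ with
\[\E_{a\in\Sigma_x}\Psi(\rho\cup\{x\mapsto a\})\le(1-p\varepsilon)\Psi(\rho).\]
\end{claim}
\begin{proof}[Proof of the claim]
Give each variable $x\notin\dom(\rho)$ the alphabet $\Sigma_x\times[m]$, and call the second component its \emph{color}. Let $D_j$ consist of all terms that arise from a term of $D|_\rho$ by giving each of its variables a color other than $j$. Each $D_j$ has at most $(m2^L)^w<2^s$ terms. A term has at most $w$ variables and therefore misses one of the $w+1$ colors. So $D_1\cup\dots\cup D_m$ is a tautology. The variables of color $j$ are distributed like $T$, so $\Pr[K(D_j)]=\Psi(\rho)$.

By Theorem~\ref{thm:influence}, there are $j$ and $x$ such that $K=K(D_j)$ satisfies $\Inf_x(K)>\varepsilon\Psi(\rho)$. Let $\Psi^*$ be the probability of $K$ given that $x$ has color $j$. Let $\Psi^\circ$ be its probability given that $x$ has another color. Then
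\[\Psi(\rho)=p\Psi^*+(1-p)\Psi^\circ\qquad\text{and}\qquad\Psi^\circ=\E_a\Psi(\rho\cup\{x\mapsto a\}).\]

For an assignment $g$, let $g^*$ be $g$ with the color of $x$ set to $j$. Then $g^*$ satisfies exactly those terms of $D_j$ that avoid $\{x\}$ and are satisfied by $g$. So $g\in K$ implies $g^*\in K$, and whether $g^*\in K$ does not depend on $g(x)$. For $g'=g^{(x)}$ it follows that
\[\Inf_x(K)=\Pr[g\in K,\ g'\notin K]\le\Pr[(g')^*\in K,\ g'\notin K]=\Psi^*-\Psi(\rho).\]
Hence $\Psi^*\ge(1+\varepsilon)\Psi(\rho)$, and therefore
\[(1-p)\Psi^\circ\le(1-p-p\varepsilon)\Psi(\rho)\le(1-p)(1-p\varepsilon)\Psi(\rho).\qedhere\]
\end{proof}

Let $d=\lceil t/(p\varepsilon)\rceil$, which is polynomial in $w,L,k,u$. At a node with answers $\rho$, the tree stops if $\Psi(\rho)<e^{-t}$ or if it has made $d$ queries. Otherwise it queries the variable from Claim~\ref{cl:step}.

Run the tree on a random assignment. Let $X_i=\Psi(\rho)$ if the run reaches a node $\rho$ at depth $i$ with $\Psi(\rho)\ge e^{-t}$, and let $X_i=0$ otherwise. By Claim~\ref{cl:step} we have $\E X_{i+1}\le(1-p\varepsilon)\E X_i$ for $i<d$, and hence $\E X_d\le e^{-t}$. At the leaf $\rho$ that the run reaches, we have $\Psi(\rho)\le e^{-t}+X_d$. So $\E\,\Psi(\rho)\le2e^{-t}$.

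Conditioned on the leaf, the unqueried variables are uniform. If the assignment is not $k$-robust, then some set $Y$ of at most $k$ unqueried variables meets all satisfied terms. We have $Y\subseteq T$ with probability at least $p^k$. So the probability of not being $k$-robust is at most $p^{-k}\cdot2e^{-t}\le e^{-u}$.
\end{proof}

\subsection{Choosing a Solution}

Fix a tautology $D$ of width at most $w$, a decision tree, and an integer $\ell\ge4$. The \emph{load} of a variable $x$ under a distribution on $D$ is the probability that the chosen term meets $\{x\}$.

For an assignment $f$, let $P(f)$ be the set of distributions that are supported on terms satisfied by $f$ and give load at most $1/\ell$ to every variable outside $Q(f)$. This set is compact and convex. If it is nonempty, let $\mu_f$ be its unique element of maximum entropy. Otherwise let $\mu_f$ be the point mass on some fixed term satisfied by $f$.

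\begin{lemma}\label{lem:stable}
Let $f$ be $2w\ell$-robust, let $x\notin Q(f)$, and let $f'$ agree with $f$ outside $\{x\}$. Then
\[\Delta(\mu_f,\mu_{f'})\le3\sqrt{\ln(2\ell|D|)/\ell}.\]
\end{lemma}
\begin{proof}
Put $\eta=1/\ell$ and $Q=Q(f)$. Since $x$ is not queried, $Q(f')=Q$. Also, $f$ and $f'$ satisfy the same terms among those that avoid $\{x\}$. So $P(f)$ and $P(f')$ contain the same distributions that give load $0$ to $x$. Let $P^\circ$ be the set of these distributions.

By robustness we can successively choose terms $c_1,\dots,c_{2\ell}$ satisfied by $f$ such that $c_i$ avoids $\{x\}$ and the sets $\dom(c_{i'})\setminus Q$ for $i'<i$. Repetitions are allowed. Let $\upsilon$ be the distribution of $c_i$ for uniform $i$. It gives load at most $\eta/2$ to every variable outside $Q$. So $\upsilon\in P^\circ$, and all three sets are nonempty. Let $\mu^\circ$ be the element of maximum entropy in $P^\circ$.

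Let $\mu$ be $\mu_f$ or $\mu_{f'}$, and let $\mu_1$ be $\mu$ conditioned on avoiding $\{x\}$. This condition has probability at least $1-\eta$. So $\mu_1$ has loads at most $\eta/(1-\eta)$ outside $Q$, and $\mu=(1-2\eta)\mu_1+2\eta\mu_2$ for some distribution $\mu_2$ on $D$.

Consider $\mu'=(1-2\eta)\mu_1+2\eta\upsilon$. Since $1-2\eta\le(1-\eta)^2$, its loads outside $Q$ are at most $\eta(1-\eta)+\eta^2=\eta$. Hence $\mu'\in P^\circ$. Applying \eqref{eq:mix} to $\mu'$ and to $\mu$ gives
\[H(\mu^\circ)\ge H(\mu')\ge(1-2\eta)H(\mu_1)\ge H(\mu)-\gamma,\qquad\text{where }\gamma=2\eta\ln(2\ell|D|).\]

The midpoint $\bar\mu=(\mu+\mu^\circ)/2$ lies in the convex set over which $\mu$ maximizes the entropy. With Pinsker's inequality we obtain
\[\frac\gamma2\ge H(\bar\mu)-\frac{H(\mu)+H(\mu^\circ)}2=\frac{\KL(\mu\,\|\,\bar\mu)+\KL(\mu^\circ\,\|\,\bar\mu)}2\ge\frac{\Delta(\mu,\mu^\circ)^2}2.\]
So both $\mu_f$ and $\mu_{f'}$ are within distance $\sqrt\gamma$ of $\mu^\circ$. The lemma follows since $2\sqrt2<3$.
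\end{proof}

Correlated sampling \cite{KT02,Hol07} turns close distributions into equal answers.

\begin{lemma}\label{lem:pick}
For every finite nonempty set $D$ there are a random variable $R$ and a map $\pick$ with the following properties. For all distributions $\mu,\mu'$ on $D$, the element $\pick(\mu,R)$ lies in the support of $\mu$, and
\[\Pr[\pick(\mu,R)\ne\pick(\mu',R)]\le2\Delta(\mu,\mu').\]
\end{lemma}
\begin{proof}
Let $R$ be an infinite sequence of independent uniform pairs $(c,\theta)\in D\times[0,1)$. Say that $\mu$ accepts $(c,\theta)$ if $\theta<\mu(c)$. Let $\pick(\mu,R)$ be the $c$ of the first pair that $\mu$ accepts. If there is none, which has probability $0$, take a fixed element of the support.

Write $\Delta=\Delta(\mu,\mu')$. The first pair that is accepted by at least one of $\mu,\mu'$ is accepted by both with probability
\[\frac{\sum_c\min\{\mu(c),\mu'(c)\}}{\sum_c\max\{\mu(c),\mu'(c)\}}=\frac{1-\Delta}{1+\Delta}\ge1-2\Delta.\qedhere\]
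\end{proof}

\section{Oracles with a One-Way Function and a Solver for TFNP}\label{sec:oracle}

\paragraph{Idea of the construction.}
We use one oracle for the primitive and one for the attack, as in \cite{Sim98,HR04}. The function $f$ is random, and $\Solve$ answers each instance by the stable choice from Section~\ref{sec:stable}. We run an inverter on a random string $y$, and only afterwards plant $y$ at a random position $x$. With high probability this changes no oracle answer. So the run carries no information about $x$.

\subsection{Definitions for the Oracle Construction}

\paragraph{Total circuits.}
We consider Boolean circuits $C$ with one output and with oracle gates for a function from $\F$. They are encoded as bit strings of length $|C|\ge2$, in such a way that $C$ has at most $|C|$ oracle gates, each with at most $|C|$ inputs. We call $C$ \emph{total} if for every injective $f\in\F$ there is an $s$ with $C^f(s)=1$.

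\paragraph{The tautology of a circuit.}
Let $C$ be total and let $\sigma=|C|$. The variables are the nonempty strings $x$ of length at most $\sigma$, with alphabets $\Sigma_x=\{0,1\}^{3|x|}$. We identify $f\in\F$ with its restriction to these variables. The DNF $D_C$ consists of the terms $c$ of width at most $\sigma$ that are of one of two kinds.
\begin{enumerate}
\item There is an $s$ such that the evaluation of $C$ on $s$ with oracle answers from $c$ asks only strings in $\dom(c)$ and outputs $1$. We say that $c$ \emph{certifies} $s$.
\item The term $c$ assigns the same value to two different strings.
\end{enumerate}
An injective assignment extends to an injective function in $\F$, so it satisfies a term of the first kind. Every other assignment satisfies a term of the second kind. Hence $D_C$ is a tautology.

\paragraph{Parameters.}
We use
\[w=\sigma,\qquad L=4\sigma+1,\qquad \ell=2^{\lceil\log\sigma\rceil^2+1},\qquad k=2w\ell,\qquad u=2\sigma.\]
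Then $1+\sum_x|\Sigma_x|\le2^L$ and $|D_C|\le2^{wL}$. Fix a decision tree for $D_C$ according to Theorem~\ref{thm:robust}. Let $Q_C(f)$ be its set of queries, and let $\mu_{C,f}$ be the distribution from Lemma~\ref{lem:stable}. We say that $f$ is \emph{good for $C$} if it is $k$-robust. Theorem~\ref{thm:robust} and Lemma~\ref{lem:stable} give the following, with absolute constants in the asymptotic notation.
\begin{itemize}
\item[S1] $|Q_C(f)|\le2^{O(\log^2\sigma)}$ for all $f$.
\item[S2] A random $f$ is good for $C$ with probability at least $1-e^{-2\sigma}$.
\item[S3] If $f$ is good for $C$, and $f'$ differs from $f$ at most at one string $x\notin Q_C(f)$, then $\Delta(\mu_{C,f},\mu_{C,f'})\le O(\sigma)\cdot2^{-(\log^2\sigma)/2}$.
\end{itemize}

\subsection{Oracle Construction}

Choose $f\in\F$ by drawing all its values independently and uniformly. Independently, for each total circuit $C$, draw $R_C$ as in Lemma~\ref{lem:pick} for the set $D_C$. Let $R$ be the family of all $R_C$. The oracle $\Solve_{f,R}$ is defined as follows.
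\begin{itemize}
\item If the query is not a total circuit, the answer is $\bot$.
\item For a total circuit $C$, let $c=\pick(\mu_{C,f},R_C)$. The answer is the smallest $s$ that $c$ certifies, or $\bot$ if there is none.
\end{itemize}

\subsection{Properties of the Oracles}

\begin{claim}\label{cl:solves}
With probability at least $1/2$, the function $f$ is injective. In this case, for every total circuit $C$, the answer $\Solve_{f,R}(C)$ is a string $s$ with $C^f(s)=1$.
\end{claim}
\begin{proof}
The probability of a collision is at most $\sum_{n\ge1}\binom{2^n}22^{-3n}\le1/2$. The chosen term is always satisfied by $f$. If $f$ is injective, then this term is of the first kind.
\end{proof}

\begin{lemma}\label{lem:oneway}
Let $A$ be a PPT oracle machine. Over the choice of $f$, $R$, a uniform $x\in\{0,1\}^n$, and the coins of $A$, the probability that $A^{f,\Solve_{f,R}}(1^n,f(x))$ outputs a preimage of $f(x)$ is at most $2^{-\Omega(\log^2n)}$.
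\end{lemma}
\begin{proof}
Let the polynomial $T=T(n)$ bound the running time of $A$. In addition to $f$, $R$, $x$, and the coins, draw an independent uniform $y\in\{0,1\}^{3n}$. Let $f'$ be $f$ with the value at $x$ replaced by $y$. Then $(f',R,x)$ has the same distribution as $(f,R,x)$, and $f'(x)=y$. So it suffices to bound the probability that the \emph{planted run} $A^{f',\Solve_{f',R}}(1^n,y)$ outputs an $f'$-preimage of $y$.

We compare it with the \emph{reference run} $A^{f,\Solve_{f,R}}(1^n,y)$ on the same coins. The reference run does not depend on $x$. Consider four events.
\begin{itemize}
\item[E1] There is a total circuit $C$ with $|C|\ge n$ for which $f$ is not good.

By S2, the probability is at most $\sum_{\sigma\ge n}2^\sigma e^{-2\sigma}\le2^{1-n}$.

\item[E2] The string $y$ has a preimage under $f$.

The probability is at most $2^{-2n}$.

\item[E3] The reference run queries $f$ at $x$, or outputs $x$, or asks a total circuit $C$ with $x\in Q_C(f)$.

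By S1, this concerns a set of at most $T+1+T\cdot2^{O(\log^2T)}$ strings, and the set is independent of $x$. So the probability is at most $2^{-n+O(\log^2n)}$.

\item[E4] The reference run asks a total circuit $C$ with $|C|\ge n$ such that $f$ is good for $C$, $x\notin Q_C(f)$, and $\pick(\mu_{C,f},R_C)\ne\pick(\mu_{C,f'},R_C)$.

Fix $f$, $x$, $y$, and the coins. The $i$-th distinct total circuit $C$ asked in the reference run is determined by the variables $R_{C'}$ of the circuits $C'$ asked before it. Conditioned on these, $R_C$ still has its original distribution. By Lemma~\ref{lem:pick} and S3, this circuit causes E4 with probability at most $2^{-\Omega(\log^2n)}$. A union bound over $i\le T$ gives a bound of the same form.
\end{itemize}

Assume that none of these events occurs. We check that every query of the reference run has the same answer relative to $f'$ and $\Solve_{f',R}$. For queries to $f$, this holds because E3 fails. The answer $\bot$ to a query that is not a total circuit does not depend on $f$. For a total circuit with $|C|<n$, the string $x$ is not a variable of $D_C$. For a total circuit with $|C|\ge n$, the chosen terms agree because E1, E3, and E4 fail.

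So the two runs coincide, and they have the same output $x'$. Since E3 fails, $x'\ne x$. Since E2 fails, $x'$ is not an $f$-preimage of $y$. Hence $x'$ is not an $f'$-preimage of $y$ either.
\end{proof}

\begin{theorem}\label{thm:oracle}
There are an injective function $f\in\F$ and an oracle $\Solve$ such that both of the following hold.
\begin{enumerate}
\item[(i)] For every total circuit $C$, the answer $\Solve(C)$ is a string $s$ with $C^f(s)=1$.
\item[(ii)] No PPT oracle machine with access to $f$ and $\Solve$ inverts $f$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix a PPT oracle machine $A$. For given $(f,R)$, let $a_n(f,R)$ be its success probability at length $n$. By Markov's inequality, $a_n(f,R)>n^2\,\E[a_n]$ holds with probability at most $1/n^2$. By the Borel--Cantelli lemma, with probability $1$ this happens for only finitely many $n$. By Lemma~\ref{lem:oneway}, $a_n(f,R)$ is then negligible.

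There are only countably many machines, so (ii) holds with probability $1$. By Claim~\ref{cl:solves}, some pair $(f,R)$ satisfies all requirements.
\end{proof}

\begin{corollary}\label{cor:main}
There is no black-box construction of a hard $\TFNP$ problem from injective one-way functions, and hence none from one-way functions.
\end{corollary}
\begin{proof}
Suppose that $(p,M)$ satisfies Definition~\ref{def:bb}, and take $f$ and $\Solve$ from Theorem~\ref{thm:oracle}. From an instance $i$ we can compute in polynomial time an oracle circuit $C_i$ with the following property. Relative to every function in $\F$, it accepts exactly the fixed-length encodings of those $s$ with $|s|\le p(|i|)$ for which $M$ accepts $(i,s)$. By B1, $C_i$ is total.

So decoding $\Solve(C_i)$ defines a function $S$ that solves every instance relative to $f$. By B2, some PPT machine with access to $f$ and $S$ inverts $f$. Its calls to $S$ can be simulated with $\Solve$. This contradicts Theorem~\ref{thm:oracle}(ii).
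\end{proof}

\begin{remark}
The corollary is insensitive to two common variations of the definition.
\begin{enumerate}
\item[(i)] It suffices to require B1 for one-way functions. On a given instance, $M$ can only query strings up to some length. Every injective function in $\F$ agrees up to that length with an injective finite modification of our $f$, which is still one-way.
\item[(ii)] Constructions that expect a length-preserving one-way function are covered as well. Apply them to the function that evaluates $f$ on the first $\lfloor n/3\rfloor$ bits of an $n$-bit input and pads the result with zeros. An inverter for this function yields an inverter for $f$.
\end{enumerate}
\end{remark}

\section{Conclusion and Open Questions}

We have shown that one-way functions, even injective ones, do not yield a hard total search problem through black-box constructions. The reason is a property of totality itself. On almost all inputs, a narrow tautology has a solution that is easy to find or many disjoint solutions. In both cases a solver can answer without revealing a planted preimage. The result cannot be extended to one-way permutations, since these give a hard problem in PPP.

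Our circuits contain gates for $f$ but not for $\Solve$, and our reductions are uniform. This leaves the following questions.
\begin{itemize}
\item Does the separation persist if the constructed problem may also call $\Solve$, provided that it is total for all oracles?
\item Does it persist for reductions that receive advice depending on the oracles?
\item Is there a black-box construction of a hard $\TFNP$ problem from public-key encryption?
\end{itemize}
We have made no attempt to optimize the polynomial bounds in Theorems~\ref{thm:influence} and~\ref{thm:robust}. It would be interesting to determine their correct exponents.

\end{document}
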